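\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{bbm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=purple,citecolor=blue]{hyperref}

\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
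\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{A Borel theorem for braided tensor categories of moderate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cC$ be a finitely generated braided tensor category of moderate growth, not necessarily semisimple, over an algebraically closed field of any characteristic.
We prove that $\cC$ has a Borel subgroup, in the following sense.
After a field extension, there is a central tensor functor from $\cC$ onto a tensor category whose simple objects generate a braided category which is graded by a lattice and has finite trivial component.
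This is a braided counterpart of Deligne's theorem.
If $\cC$ has trivial M\"uger center, it embeds $\cC$ in a relative Drinfeld center, like the representation category of a quantum group.
We deduce that in every braided tensor category of moderate growth, growth dimensions are algebraic integers, symmetric powers grow polynomially, and $X^{\otimes n}$ has only polynomially many distinct composition factors.
These results apply to $C_1$-cofinite modules over a large class of vertex operator algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Bbbk$ be an algebraically closed field of any characteristic, and let $\cC$ be a braided tensor category over $\Bbbk$.
Our terminology follows \cite{EGNO}, so $\cC$ is abelian and rigid, its objects have finite length, and tensor functors are exact.
We do not ask that $\cC$ be semisimple or pivotal, or that it have projective objects.
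Write $\ell(X)$ for the length of $X$, and $\gd(X):=\lim_n \ell(X^{\otimes n})^{1/n}$ for its \emph{growth dimension}.
The category $\cC$ has \emph{moderate growth} if $\gd(X)<\infty$ for all $X$.\footnote{Equivalently, $\dim\End(X^{\otimes n})$ grows at most exponentially for every $X$; see Remark \ref{rem:End}. In \cite{EP}, the term refers to the a priori weaker condition that $\dim\End(X^{\otimes n})<n!$ for some $n$.}

A tensor functor $F:\cC\to\cD$ is \emph{central} if it is equipped with a braided lift to the Drinfeld center $\cZ(\cD)$, and \emph{surjective} if every object of $\cD$ is a subquotient of some $F(X)$.
We allow $\cD$ to be defined over an algebraically closed extension $K$ of $\Bbbk$.
Let $\cE\subset\cD$ be the tensor subcategory generated by the simple objects.
We call $F$ \emph{parabolic} if it is central and surjective, and $\cE$ is equipped with a lift to $\cZ(\cD)$ which centralizes the lift of $\cC$.
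This makes $\cE$ braided.
We call $F$ a \emph{Borel functor} if moreover $\cE$ is \emph{toral}, meaning that $\cE=\bigoplus_{\lambda\in\Lambda}\cE_\lambda$ is faithfully graded by a lattice $\Lambda\cong\bbZ^r$ and $\cE_0$ is a finite tensor category.

The model is restriction from a quantum group to its Borel subalgebra.
There the simple objects of $\cD$ are characters of the torus, the $R$-matrix gives the central structure, and $\Lambda$ is the weight lattice.
We show in \S\ref{sec:main} that this structure is forced by moderate growth alone.

\begin{thm}\label{thm:Borel}
Every finitely generated braided tensor category of moderate growth admits a Borel functor.
\end{thm}

Conversely, a braided tensor category with a Borel functor has moderate growth (\S\ref{sec:hyp}).

For symmetric categories, the consequences of moderate growth have been studied extensively.
Deligne \cite{Del} produced a fiber functor to supervector spaces in characteristic zero.
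In positive characteristic, there are fiber functors to Verlinde categories if $\cC$ is Frobenius exact \cite{CEO1} or finite \cite{CF,OAI}.
For braided categories, the published structure theorems that we know of assume more, such as prescribed fusion rules \cite{KW} or trivial double braiding on simple objects \cite{EG}.
Etingof and Penneys \cite{EP} discovered that in the braided setting moderate growth forces rigidity, and McRae \cite{McR} extended this to negligible objects.
Theorem \ref{thm:Borel} describes what the resulting rigid categories look like.
Its proof does not use Deligne's theorem, and it says nothing about the finite category $\cE_0$, which can be very general (\S\ref{sec:finite}).

Our first application concerns triangular decompositions.
Let $\cZ_\cE(\cD)$ be the relative center, that is, the centralizer of $\cE$ in $\cZ(\cD)$.
Algebraic approaches to logarithmic Kazhdan--Lusztig correspondences \cite{CLR} start from a commutative algebra whose simple modules are all local, and embed $\cC$ in such a relative center.
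We obtain an embedding of this kind with no input of that sort.

\begin{cor}\label{cor:embed}
In Theorem \ref{thm:Borel}, suppose that every transparent object of $\cC$ is a multiple of $\one$.
Then the braided functor $\cC\to\cZ_\cE(\cD)$ is fully faithful after extending scalars to $K$.
\end{cor}

The second application, proved in \S\ref{sec:growth}, says that $\cC$ grows like the representation category of an algebraic group.
Let $\Sym^nX$ denote the coinvariants of the braid group in $X^{\otimes n}$.

\begin{thm}\label{thm:growth}
Let $\cC$ be a braided tensor category of moderate growth, and let $X\in\cC$.
\begin{enumerate}[label=(\roman*)]
\item The function $\gd$ extends to a homomorphism from the Grothendieck ring of $\cC$ to $\bbR$, and $\gd(X)$ is an algebraic integer. More precisely, $\gd(X)$ is a sum of square roots of Frobenius--Perron dimensions of objects of a finite braided tensor category.
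\item The sum $\sum_S\gd(S)^2$, over the isomorphism classes of composition factors $S$ of $X^{\otimes n}$, is bounded by a polynomial in $n$. In particular, so is the number of these classes.
\item The length of $\Sym^nX$ is bounded by a polynomial in $n$. Thus every finitely generated commutative algebra in $\Ind\cC$ has polynomial growth.
\end{enumerate}
\end{thm}

For symmetric $\cC$, the first assertion of (i) is \cite[Conj.~8.1.7]{CEO2}.\footnote{For symmetric categories that fiber over the Verlinde category $\mathrm{Ver}_p$, polynomial bounds on the composition factors of $X^{\otimes n}$ appear in \cite[Thm.~5.3]{EK}.}

Third, let $V$ be a simple $\bbZ$-graded self-contragredient vertex operator algebra whose category $\cC^1_V$ of $C_1$-cofinite grading-restricted generalized modules is closed under contragredients.
By \cite[Thms.~1.4 and 4.4]{McR}, $\cC^1_V$ is a braided tensor category in which $\dim\End(W^{\boxtimes n})$ grows at most exponentially for each $W$.
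Hence:

\begin{cor}\label{cor:VOA}
Every finitely generated tensor subcategory of $\cC^1_V$ admits a Borel functor.
For $W\in\cC_V^1$, the fusion power $W^{\boxtimes n}$ has polynomially many distinct composition factors, and $\ell(W^{\boxtimes n})^{1/n}$ converges to an algebraic integer.
\end{cor}

Finally, consider a Cauchy complete rigid braided $\Bbbk$-linear category with $\End(\one)=\Bbbk$ in which $\dim\End(X^{\otimes n})$ grows at most exponentially for each $X$.
It has a semisimplification by \cite[Cor.~1.7]{EP}, and Theorem \ref{thm:growth} applies to it.

\begin{cor}
In such a category, $X^{\otimes n}$ has polynomially many isomorphism classes of non-negligible indecomposable summands.
The exponential growth rate of their number, counted with multiplicity, is an algebraic integer.
\end{cor}

The proof of Theorem \ref{thm:Borel} imitates the way parabolic subgroups appear at the boundary of a compactification of a reductive group \cite{Vin,Gan}.
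The ring of functions on the group is replaced by the canonical algebra $L$ of $\cC\boxtimes\cC^\rev$.
A valuation on $L$ has a residue category, which receives commuting functors from $\cC$ and $\cC^\rev$.
The main step (Lemma \ref{lem:Smith}) is a theorem of elementary divisors, which shows that these two functors have the same composition factors.
It rests on a version of the $n!$ count of \cite{EP}.
The resulting functor is parabolic, and we iterate until no valuation breaks up a simple generator.

\section{Proofs}

\subsection{Auxiliary lemmas}\label{sec:aux}
We will pass through monoidal categories that are not known in advance to be rigid.
In this subsection, $\cA$ is a Grothendieck abelian category with a monoidal product that preserves colimits in each variable.
We assume that $\cA$ is generated by \emph{rigid} objects, that is, objects $N$ with both a left dual $N^*$ and a right dual.
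The \emph{mirror} of a statement is the same statement for the reversed tensor product.

Call $N$ \emph{flat} if $-\otimes N$ is exact.
Rigid objects and their left duals are flat, and for rigid $N$ the functor $N\otimes-$ is exact as well.
We compute $\Tor$ using resolutions by sums of rigid objects.
Thus an extension of flat objects is flat, and $Z\otimes-$ preserves any short exact sequence whose last term is flat.
Filtrations of objects are finite, and we call their successive quotients \emph{layers}.
A filtration is \emph{rigid} if its layers are.

A morphism $f:P\to Q$ of rigid objects gives
\[
x_f:=(f\otimes1)\coev_P=(1\otimes f^*)\coev_Q:\one\to Q\otimes P^*.
\]
Call $f$ \emph{left regular} if $x_f$ factors through the image of $f\otimes f^*:P\otimes Q^*\to Q\otimes P^*$, and \emph{regular} if the mirror condition holds too.
This is an internal form of the condition $f=fgf$.
Parts (i) and (iii) of the next lemma are variants of \cite[Lem.~4.2]{EP} and \cite[Thm.~A.2]{SY}.

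\begin{lem}\label{lem:duals}
\mbox{}
\begin{enumerate}[label=(\roman*)]
\item Let $f:P\to Q$ be a morphism of objects with left duals. If $(\coker f)\otimes-$ preserves the kernel of $f^*$, then $\ker f^*$ is a left dual of $\coker f$. If $-\otimes\coker f^*$ preserves the kernel of $f$, then $\coker f^*$ is a left dual of $\ker f$.
\item The kernel, image and cokernel of a regular morphism are rigid.
\item Suppose that all simple objects of $\cA$ are rigid, and that $\cA$ is generated by a class of rigid objects of finite length closed under finite sums, tensor products and duals. Then the objects of finite length form a rigid monoidal category.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The evaluation of $Q$ induces $\ker f^*\otimes\coker f\to\one$.
The composite $\one\to Q\otimes Q^*\to\coker f\otimes Q^*$ is killed by $1\otimes f^*$, so it lands in $\coker f\otimes\ker f^*$.
The zig-zag identities follow from those for $Q$, as $Q\to\coker f$ is epic and $\ker f^*\to Q^*$ is monic.
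The second statement is the mirror of the first, applied to $f^*$.

(ii) Pulling back $f\otimes f^*$ along $x_f$ gives an epimorphism $u:U\to\one$ and a morphism $g:U\otimes Q\to P$ with $fg(1\otimes f)=u\otimes f$.
Then $\pi:=u\otimes1-g(1\otimes f):U\otimes P\to P$ lands in $N:=\ker f$, and it is $u\otimes1$ on $U\otimes N$.
Let $Z\in\cA$.
On $U\otimes\ker(f\otimes1_Z)$, the morphism $\pi\otimes1_Z$ is the epimorphism $u\otimes1$, so $N\otimes Z\to\ker(f\otimes1_Z)$ is epic.
If $N'$ is its kernel, then $u\otimes1:U\otimes N'\to N\otimes Z$ factors through the zero morphism to $U\otimes P\otimes Z$, so $N'=0$.
Thus $-\otimes Z$ preserves $\ker f$.
Likewise $Z\otimes-$ preserves $\ker f^*$.
By (i) and its mirror, $\ker f$ and $\coker f$ are rigid.
Now apply (i) and its mirror to $Q\to\coker f$.

(iii) Tensoring on either side with an object of finite length is exact.
Such an object is the cokernel of a morphism between generators.
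So these objects are closed under tensor products and, by (i), have duals of finite length.
\end{proof}

By (i) and induction, a rigid filtration of a rigid object $P$ gives a filtration of $P^*$ whose layers are the left duals of the given ones.
Also, filtrations with flat layers on $P$ and $Q$ give a filtration of $P\otimes Q$ whose layers are the tensor products of their layers.

For the rest of this subsection, assume that $\one\in\cA$ is simple and that $\otimes$ is bilinear over the field $K:=\End(\one)\supset\Bbbk$.
Let $\cB$ be a braided tensor category over $\Bbbk$, and let $\Phi:\cB\to\cA$ be a $\Bbbk$-linear central monoidal functor.
As in \cite{EP}, for $w\in S_m$ let $\beta_w$ be the permutation braid in which each strand passes under those that start to its left, whenever it crosses them.
The half-braiding $\Phi(Z)\otimes M\to M\otimes\Phi(Z)$ is natural in $M$, so any morphism of $\cA$ may be slid along an under-strand.

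\begin{lem}\label{lem:count}
Suppose that $\Phi(Z)$ has a filtration with flat layers $G_i$, and let $m$ be a positive integer with $m\le\sum_i\dim_K\Hom(\one,G_i)$.
Then $m!\le\dim\End(Z^{\otimes m})$, and hence $m\le3\gd(Z)^2$.
In particular, a rigid filtration of $\Phi(Y)$ has at most $3\gd(Y\otimes Y^*)^2$ nonzero layers.\footnote{Compare \cite[Lem.~8.1.2, Rem.~8.1.3]{CEO2}, which treat braided tensor functors.}
\end{lem}

\begin{proof}
Write $G_i=Z_i/Z_{i-1}$, and let $\pi_i:\Phi(Z)\to\Phi(Z)/Z_{i-1}$ be the projection.
Choose $e_a\in\Hom(\one,G_{i(a)})$ for $1\le a\le m$, with $i(1)\ge\dots\ge i(m)$, such that those with the same $i(a)$ are linearly independent.
Let $N_a\subset Z_{i(a)}$ be the preimage of $\im e_a$, with its epimorphism $q_a:N_a\to\one$.
On $N_a$, the projection $\pi_i$ is $e_aq_a$ if $i=i(a)$, and zero if $i>i(a)$.

Fix a rearrangement $(j_1,\dots,j_m)$ of $(i(1),\dots,i(m))$, and restrict $(\pi_{j_1}\otimes\dots\otimes\pi_{j_m})\Phi(\beta_w)$ to $N_1\otimes\dots\otimes N_m$.
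The last strand of $\beta_w$ is under all the others, so we may slide $\pi_{j_{w(m)}}$ down to its start.
Since $i(m)$ is the smallest index, the result is zero unless $j_{w(m)}=i(m)$.
In that case the strand factors through $\one$, and we erase it and repeat.
So the restriction vanishes unless $j_{w(a)}=i(a)$ for all $a$, and it is then
\[
(e_{w^{-1}(1)}\otimes\dots\otimes e_{w^{-1}(m)})\circ(q_1\otimes\dots\otimes q_m).
\]
These morphisms are linearly independent, because $q_1\otimes\dots\otimes q_m$ is epic and the targets of the $\pi_i$ are flat.
Each $w$ occurs for one rearrangement, so the $m!$ morphisms $\beta_w$ are linearly independent.
As length is supermultiplicative, we get
\[
(m/3)^m\le m!\le\dim\End(Z^{\otimes m})\le\ell(Z^{\otimes m})^2\le\gd(Z)^{2m}.
\]
For the last claim, a rigid filtration of $\Phi(Y)$ with layers $A_i$ gives a filtration of $\Phi(Y\otimes Y^*)$ with layers $A_i\otimes A_j^*$, and $\coev_{A_i}\neq0$ when $A_i\ne0$.
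\end{proof}

\begin{rem}\label{rem:End}
Take $\cA=\Ind\cB$ and $Y=X^{\otimes n}$.
If $\dim\End((X\otimes X^*)^{\otimes n})\le C^n$ for all $n\geq1$, then $m=\ell(Y)$ satisfies $m!\le C^{nm}$, so $m\le3C^n$.
Thus exponential bounds on endomorphism algebras imply moderate growth.
The converse is clear.
\end{rem}

The following is where the counting argument of \cite[\S2.2]{EP} enters.

\begin{lem}\label{lem:regular}
Suppose that $\cB$ has moderate growth and that $Y_1,Y_2\in\cB$ centralize each other.
Let $A$ and $A'$ be layers of rigid filtrations of $\Phi(Y_1)$ and $\Phi(Y_2)$, respectively.
Then every morphism $f:A'\to A$ is regular.
\end{lem}

\begin{proof}
By mirror symmetry, it suffices to prove left regularity.
Put $B:=A'^*$, $M:=\im f\subset A$ and $M':=\im f^*\subset B$.
For subobjects of two tensor factors, a dot denotes the image of their tensor product.
The morphism $x:=x_f:\one\to A\otimes B$ factors through $M\otimes B$ and through $A\otimes M'$.
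We must show that it factors through $M\cdot M'$.

We first construct an isomorphism $s:B\otimes A\to A\otimes B$ with
\begin{equation}\label{eq:s}
s(M'\otimes A)=A\otimes M',\qquad s(B\cdot M)\subset M\otimes B.
\end{equation}
Put $U:=\Phi(Y_1)$ and $U':=\Phi(Y_2^*)$.
Write $A=G/G_0$ and $B=H/H_0$, using terms of the rigid filtration of $U$ and of the dual filtration of $U'$.
The braiding $\sigma:U'\otimes U\to U\otimes U'$ is both the half-braiding of $U'$ and the inverse of the half-braiding of $U$.
So for all subobjects $N\subset U$ and $N'\subset U'$,
\[
\sigma\big((N'\otimes U)\cap(U'\otimes N)\big)=(U\otimes N')\cap(N\otimes U').
\]
The left intersection contains $N'\cdot N$, with equality if $\Tor_1(U'/N',U/N)=0$.
The right one equals $N\cdot N'$ if $\Tor_1(U/N,U'/N')=0$.
Hence $\sigma(N'\cdot N)=N\cdot N'$ for $N\in\{G_0,G\}$ and any $N'$, while $\sigma(H\cdot N)\subset N\cdot H$ for any $N$.
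Since $B\otimes A=H\cdot G/(H_0\cdot G+H\cdot G_0)$, and similarly for $A\otimes B$, we obtain $s$ satisfying \eqref{eq:s}.

For $1\le i\le n$, define a linear map
\[
\Theta_i:\Hom(\one,A^{\otimes n-1}\otimes B^{\otimes n-1})\to\Hom(\one,A^{\otimes n}\otimes B^{\otimes n})
\]
by inserting $x$ after the first $i-1$ factors, and then using $s$ to carry the new $B$ to the right across the remaining $n-i$ copies of $A$.
Let $E_0:=K$ and $E_n:=\sum_i\Theta_i(E_{n-1})$.
By \eqref{eq:s} and induction, every element of $E_n$ factors through $A^{\otimes p-1}\otimes M\otimes A^{\otimes n-p}\otimes B^{\otimes n}$, for each $p$.

Suppose that $x$ does not factor through $M\cdot M'$.
As $\one$ is simple, $\bar x:\one\to(A\otimes B)/(M\cdot M')$ is monic.
We claim that $\dim E_n=n!$.
Otherwise, for some $n$ there is a relation $\sum_{i\ge j}\Theta_i(y_i)=0$ with $y_i\in E_{n-1}$ and $y_j\ne0$.
Use $s^{-1}$ to carry the first $B$ to the left until it follows the $j$-th $A$, and project this pair of factors to $(A\otimes B)/(M\cdot M')$.
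For $i>j$, the net effect on $\Theta_i(y_i)$ is that the new $B$ moves left across the copies of $A$ in positions $i,i-1,\dots,j+1$.
This factor starts in $M'$ and stays there by \eqref{eq:s}.
The factor in position $j$ belongs to $y_i$, is untouched, and lies in $M$.
So these terms are killed.
The term $i=j$ becomes $(1\otimes\bar x\otimes1)y_j$, and $1\otimes\bar x\otimes1$ is monic because $A$ is rigid and $B$ is flat.
Thus $y_j=0$, a contradiction.

On the other hand, $A^{\otimes n}\otimes B^{\otimes n}$ is a layer of a filtration with flat layers of $\Phi((Y_1\otimes Y_2^*)^{\otimes n})$.
Lemma \ref{lem:count} gives $n!=\dim E_n\le3\gd(Y_1\otimes Y_2^*)^{2n}$, which fails for large $n$.
\end{proof}

\subsection{Residue categories}\label{sec:residue}
Recall from \cite{Sch} that the modules over a commutative algebra $R$ in the center of a monoidal category with suitable colimits form a monoidal category.
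The free module functor is monoidal, and it takes central objects that centralize $R$ to central objects, compatibly with braidings.
In particular, for a commutative algebra $R\in\Ind\cB$, the free module functor from $\cB$ to $R$-modules is central.\footnote{Regard $R$ as a central object using the reverse braiding.}
We localize this category, in the spirit of the residue fields of \cite{BKS}.

Let $\fp\subsetneq R$ be a prime ideal, meaning that $I,J\not\subset\fp$ implies $IJ\not\subset\fp$ for subobjects $I,J\subset R$ of finite length.
Call a module \emph{torsion} if each of its finite length $\cB$-subobjects is annihilated by some finite length $I\not\subset\fp$.
Torsion modules form a localizing subcategory.
It is closed under tensoring on either side with free modules, by centrality, and hence with all modules.
So $\Tor$ with a torsion module is torsion, and the tensor product descends to the Serre quotient $\cO$.
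This is a category as at the start of \S\ref{sec:aux}, generated by the images of the free modules on objects of $\cB$.
Its unit $O$ is the image of $R$.
An ideal not contained in $\fp$ has torsion quotient, whereas $R/\fp$ is not torsion.
Therefore the image $\fm$ of $\fp$ is a proper subobject of $O$ that contains all the others.

For an ideal $J\subset O$, the objects killed by $J$ form a monoidal category $\cO/J$ of the same kind.
Reduction modulo a larger ideal is monoidal and preserves rigid filtrations.
We write $\bar N:=N/\fm N$.
The \emph{residue category} $\cO/\fm$ has simple unit, and $\Phi(Z):=Z\otimes R/\fp$ is an exact central functor $\cB\to\cO/\fm$ whose image generates.
It follows that $\otimes$ is bilinear over $\End(\one)$, so Lemmas \ref{lem:count} and \ref{lem:regular} apply.

\subsection{Valuations and the canonical algebra}\label{sec:val}
Write $Y\preceq Z$ if $Y$ is a subquotient of a finite direct sum of copies of $Z$.
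A \emph{valuation} on $\cC$ is a real function $v$ on nonzero objects which is monotone for $\preceq$ and satisfies
\[
v(Y\oplus Z)=\max(v(Y),v(Z)),\qquad v(Y\otimes Z)=v(Y)+v(Z).
\]
Since $\one\preceq Y\otimes Y^*$, we have $v(Y)+v(Y^*)\ge0$.
We call $Y$ \emph{pure} for $v$ if equality holds.
The next lemma is proved in the same way as the non-emptiness of the Berkovich spectrum \cite[Ch.~1]{Brk}.

\begin{lem}\label{lem:val}
Suppose that $\one\preceq X$ and that $\deg Y:=\min\{n\ge0\mid Y\preceq X^{\otimes n}\}$ is finite for all $Y\in\cC$.
For each nonzero $Y_0$, there is a valuation $v$ with $v(Y_0)=\lim_n\deg(Y_0^{\otimes n})/n$.
\end{lem}

\begin{proof}
Define a \emph{seminorm} in the same way as a valuation, but ask only that $p(Y\otimes Z)\le p(Y)+p(Z)$ and $p(Y^{\otimes n})=np(Y)$ for $n\geq0$.
The function $p_0(Y):=\lim_n\deg(Y^{\otimes n})/n$ is a seminorm.
Here the rule for direct sums follows by expanding $(Y\oplus Z)^{\otimes n}$ and using the braiding to reorder factors.
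Any seminorm $p\le p_0$ satisfies $p(Y)\ge-p_0(Y^*)$.
So by Zorn's lemma, there is a minimal seminorm $p\le p_0$ subject to $p(Y_0)=p_0(Y_0)$.

For nonzero $T$, set
\[
p_T(Y):=\lim_n\big(p(Y\otimes T^{\otimes n})-np(T)\big).
\]
The sequence is non-increasing and bounded below by $-p(Y^*)$.
The limit is a seminorm $p_T\le p$, with $p_T(T)=p(T)$ and $p_T(Y\otimes T)=p_T(Y)+p(T)$.
Minimality gives $p_{Y_0}=p$, so $p(Y\otimes Y_0)=p(Y)+p(Y_0)$ for all $Y$.
Then $p_T(Y_0)=p(Y_0)$ for every $T$, so $p_T=p$ for every $T$.
Thus $p$ is a valuation.
\end{proof}

We recall the properties of the canonical algebra that we need.
The functor $\otimes:\cC\boxtimes\cC^\rev\to\cC$ is central.
Its right adjoint on ind-objects takes $\one$ to a commutative algebra $L$ \cite[Lem.~3.5]{DMNO}.
Write $\cC$ as the category of finite dimensional comodules over a coalgebra $H$.
Using duality in the first factor, $\cC\boxtimes\cC^\rev$ becomes the category of $H$-bicomodules and $L$ becomes $H$.
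The image $I_Y\subset L$ of the morphism $Y^*\boxtimes Y\to L$ adjoint to evaluation is the coefficient coalgebra of $Y$.
Therefore every finite length subobject of $L$ has the form $I_Y$, and
\begin{equation}\label{eq:I}
I_Y\subset I_Z\iff Y\preceq Z,\qquad I_Y+I_Z=I_{Y\oplus Z},\qquad I_YI_Z=I_{Y\otimes Z}.
\end{equation}

Let $G:\cC\to\cD$ be a central tensor functor between categories over the same field.
The tensor functor $\cC\boxtimes\cD\to\cD$, $Y\boxtimes M\mapsto G(Y)\otimes M$, has right adjoint $M\mapsto(\one\boxtimes M)\otimes(\id\boxtimes G)(L)$, which is exact and faithful.
By the Barr--Beck theorem (cf.~\cite[Prop.~6.1]{BN}), this adjoint is an equivalence
\begin{equation}\label{eq:BB}
\Ind\cD\;\simeq\;\{(\id\boxtimes G)(L)\text{-modules in }\Ind(\cC\boxtimes\cD)\},
\end{equation}
under which the free module on $Y\boxtimes M$ corresponds to $G(Y)\otimes M$.
Taking $G=\id$, we get a monoidal natural isomorphism of $L$-modules
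\[
t_Y:(\one\boxtimes Y)\otimes L\to(Y\boxtimes\one)\otimes L.
\]
The smallest $I\subset L$ with $t_Y(\one\boxtimes Y)\subset(Y\boxtimes\one)\otimes I$ is $I_Y$.
The corresponding subobject for $t_Y^{-1}$ is $I_{Y^*}$, since $t_{Y^*}$ is the dual of $t_Y^{-1}$.

\subsection{The parabolic functor of a valuation}\label{sec:boundary}
In this subsection we prove:

\begin{prop}\label{prop:parabolic}
Let $\cC$ have moderate growth, and let $v$ be a valuation on $\cC$.
There is a parabolic functor $F_v$ on $\cC$ such that $Y$ is pure for $v$ whenever $F_v(Y)$ is simple.
\end{prop}

Let $\cG$ be the category of finite dimensional $\bbR$-graded $\Bbbk$-vector spaces with the trivial braiding, and set $\cB:=\cC\boxtimes\cC^\rev\boxtimes\cG$.
It has moderate growth.
A \emph{shift} of an object is its tensor product with a simple object of $\cG$, and we suppress shifts when writing homogeneous morphisms.
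Let $L_{\le\gamma}$ and $L_{<\gamma}$ be the sums of the $I_Y$ with $v(Y)\le\gamma$ and $v(Y)<\gamma$, respectively.
Let $z^\gamma$ be a symbol of degree $\gamma$, and form the Rees algebra
\[
R:=\bigoplus_{\gamma\in\bbR}L_{\le\gamma}z^\gamma\;\subset\;\widetilde R:=\bigoplus_{\gamma\in\bbR}Lz^\gamma,
\qquad\qquad
\fp:=\bigoplus_{\gamma\in\bbR}L_{<\gamma}z^\gamma.
\]
By \eqref{eq:I}, $R$ is a commutative algebra in $\Ind\cB$ and $\fp$ is a prime ideal.
Let $\cO,O,\fm$ be as in \S\ref{sec:residue}.

The subobject $I_Yz^{v(Y)}$ is not contained in $\fp$, so it generates the unit ideal $O$.
Hence $I_Yz^\gamma$ generates $z^{\gamma-v(Y)}O$ for $\gamma\ge v(Y)$.
It follows that every nonzero ideal of $O$ is a union of ideals $z^cO$ with $c\ge0$, and that $\fm=\bigcup_{c>0}z^cO$.
For $\eps>0$, put $O_\eps:=O/z^\eps O$ and $\cO_\eps:=\cO/z^\eps O$.

\begin{lem}\label{lem:content}
Let $f:P\to Q$ be a morphism of rigid objects in $\cO_\eps$.
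\begin{enumerate}[label=(\roman*)]
\item If $f\ne0$, there is $c\in[0,\eps)$ with $f(P)\subset z^cQ$ and $f(P)\not\subset z^c\fm Q$.
\item If $\bar f$ is regular, then $f$ is regular modulo $z^\eta$ for some $\eta\in(0,\eps]$.
\end{enumerate}
\end{lem}

\begin{proof}
Call an object \emph{finitely generated} if it is not a directed union of proper subobjects.
This property passes to quotients, and $O_\eps$ has it.
So does any $N$ with a right dual.
Indeed, if $N$ is the directed union of the $N_i$, then the coevaluation lands in ${}^*N\otimes N_i$ for some $i$, and this forces $N_i=N$.

(i) The pairing $Q^*\otimes P\to O_\eps$ defined by $f$ has nonzero, finitely generated image, which is therefore some $z^cO_\eps$ with $c<\eps$.
The morphism $f$ vanishes modulo an ideal exactly when this pairing does.

(ii) Let $T:=\coker(f\otimes f^*)$.
By assumption, the morphism $O_\eps\to T$ induced by $x_f$ lands in $\fm T=\bigcup_{\eta>0}z^\eta T$.
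Hence it lands in some $z^\eta T$.
The same argument applies to the mirror condition.
\end{proof}

Fix a nonzero $Y\in\cC$, and consider the following rigid objects of $\cO$:
\[
V:=(\one\boxtimes Y)\otimes R,\qquad W:=(Y\boxtimes\one)\otimes R.
\]
Using $t_Y$, we regard both as subobjects of $(Y\boxtimes\one)\otimes\widetilde R$, on which every $z^\gamma$ acts invertibly.
The coefficients of $t_Y$ and $t_Y^{-1}$ were identified in \S\ref{sec:val}, and they give
\begin{equation}\label{eq:lattices}
z^{v(Y)}V\subset W,\quad z^{v(Y)}V\not\subset\fm W,\qquad\quad z^{v(Y^*)}W\subset V,\quad z^{v(Y^*)}W\not\subset\fm V.
\end{equation}

\begin{lem}\label{lem:Smith}
The objects $\bar V$ and $\bar W$ have rigid filtrations with the same layers, up to order and shifts.
\end{lem}

\begin{proof}
We use a Bockstein spectral sequence whose pages are indexed by real numbers.
For $a\in\bbR$, put $V^a:=V\cap z^aW$ and $W_a:=W\cap z^{-a}V=z^{-a}V^a$.
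For $\eps>0$, define objects of $\cO_\eps$ by
\[
P_{a,\eps}:=(V^a+z^\eps V)/z^\eps V,\qquad Q_{a,\eps}:=W/(W_{a-\eps}+z^\eps W).
\]
Since $V^a\cap z^\eps V=z^\eps V^{a-\eps}=z^aW_{a-\eps}$, multiplication by $z^{-a}$ induces $\partial_{a,\eps}:P_{a,\eps}\to Q_{a,\eps}$.
Using $W_a\cap z^\eps W=z^\eps W_{a+\eps}$, we find
\begin{equation}\label{eq:page}
\ker\partial_{a,\eps}=P_{a+\eps,\eps},\qquad\coker\partial_{a,\eps}=Q_{a+\eps,\eps}.
\end{equation}

Call $(a,\eps)$ \emph{good of size $r$} if the following holds in $\cO_\eps$.
The object $V/z^\eps V$ has a rigid filtration starting with the subobject $P_{a,\eps}$, and $W/z^\eps W$ has one ending with the quotient $Q_{a,\eps}$.
The remaining layers of the two filtrations are, up to order and shifts, the same $r$ objects, and each of these is nonzero modulo $\fm$.

By \eqref{eq:lattices}, for $a\ll0$ we have $P_{a,\eps}=V/z^\eps V$ and $Q_{a,\eps}=W/z^\eps W$, so $(a,\eps)$ is good of size $0$.
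For fixed $\eps$ and $a\gg0$, we have $P_{a,\eps}=Q_{a,\eps}=0$.
It suffices to find a good pair of the latter kind and reduce modulo $\fm$.
We make three observations about a good pair $(a,\eps)$ of size $r$.

\smallskip
(1) \emph{For $0<\eta<\eps$, the pair $(a,\eta)$ is good of size $r$, and $\partial_{a,\eta}$ is the reduction of $\partial_{a,\eps}$.}
The inclusion $P_{a,\eps}\subset V/z^\eps V$ has flat cokernel, so it stays monic modulo $z^\eta$.
Thus $P_{a,\eps}$ reduces to $P_{a,\eta}$, and $V^a\cap z^\eta V\subset z^\eta V^a+z^\eps V$.
Intersecting with $V^a$ and multiplying by $z^{-a}$ gives $W_{a-\eta}\subset z^\eta W_a+W_{a-\eps}$.
So $Q_{a,\eps}$ reduces to $Q_{a,\eta}$.

\smallskip
(2) \emph{If $\partial_{a,\eps}=0$, then $(a+\eps,\eps)$ is good of size $r$.}
This is immediate from \eqref{eq:page}.

\smallskip
(3) \emph{If $\bar\partial_{a,\eps}\ne0$, then there is a good pair of size $r+1$.}
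The objects $Y\boxtimes\one$ and $\one\boxtimes Y$, and their shifts, centralize each other.
So $\bar\partial_{a,\eps}$ is regular by Lemma \ref{lem:regular}.
By (1) and Lemma \ref{lem:content}(ii), we may shrink $\eps$ so that $\partial_{a,\eps}$ is regular.
By Lemma \ref{lem:duals}(ii) and \eqref{eq:page}, the pair $(a+\eps,\eps)$ is then good, with $\im\partial_{a,\eps}$ as a new common layer.

\smallskip
By Lemma \ref{lem:count}, sizes are bounded.
Let $(a,\eps)$ be good of maximal size $r$.
We claim that $\partial_{a,\eps}=0$.
If not, Lemma \ref{lem:content}(i) gives $c\in[0,\eps)$ with
\begin{equation}\label{eq:c}
W_a\subset W_{a-\eps}+z^cW,\qquad W_a\not\subset W_{a-\eps}+z^c\fm W,
\end{equation}
and $c>0$ by (3).
By (1) and (2), the pair $(a+c,c)$ is good of size $r$.
So $\bar\partial_{a+c,c}=0$ by (3), that is, $W_{a+c}\subset W_a+\fm W\subset W_{a-\eps}+\fm W$.
But the first part of \eqref{eq:c} gives
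\[
W_a=W_{a-\eps}+z^cW_{a+c}\subset W_{a-\eps}+z^c\fm W,
\]
contradicting the second.
This proves the claim.
By (2) and induction, $(a+n\eps,\eps)$ is good of size $r$ for all $n\geq0$, and a large $n$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parabolic}]
Let $K$ be an algebraic closure of the field $K_0$ of endomorphisms of the unit of $\cO/\fm$.
Let $\cA$ be the category of objects of $\cO/\fm$ with an action of $K$ extending that of $K_0$, with tensor product over $K$.
Its unit is simple, with endomorphism field $K$.
The functor $-\otimes_{K_0}K$ is exact, faithful and monoidal.
We get an exact central functor $\Phi:\cB\to\cA$ whose image generates, and Lemma \ref{lem:Smith} remains true in $\cA$.

Let $\cB_1:=\cC\boxtimes\cG$ and $\cB_2:=\cC^\rev\boxtimes\cG$.
These subcategories of $\cB$ centralize each other.
Let $\cU\subset\cA$ be the full subcategory of objects which, for both $i=1$ and $i=2$, are isomorphic to a layer of a rigid filtration of some object of $\Phi(\cB_i)$.
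It is closed under finite sums and tensor products.
By Lemmas \ref{lem:regular} and \ref{lem:duals}(ii), it is also closed under kernels and cokernels, so it is abelian.
Its objects have finite length in $\cU$ by Lemma \ref{lem:count}.

The shifts of the objects $\Phi(Y\boxtimes Y')$ generate $\cA$, and by Lemma \ref{lem:Smith} they have filtrations with layers in $\cU$.
Let $S$ be simple in $\cU$, and take a nonzero morphism from one of these generators to $S$.
On the first term of the filtration where it is nonzero, it induces a nonzero morphism from a layer to $S$, which must be epic.
Hence $S$ is simple in $\cA$.
Thus the generators have finite length, and every simple object of $\cA$ lies in $\cU$.
By Lemma \ref{lem:duals}(iii), the objects of finite length in $\cA$ form a tensor category over $K$.

Put $F_v(Y):=\Phi(Y\boxtimes\one)$.
Let $\cD$ and $\cD_2$ be the tensor subcategories consisting of the subquotients of objects of $F_v(\cC)$ and of $\Phi(\cB_2)$, respectively.
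Then $F_v:\cC\to\cD$ is central and surjective.
The simple objects of $\cD$ lie in $\cU\subset\cD_2$, so the subcategory $\cE$ that they generate lies in $\cD\cap\cD_2$.

Let $Z\in\cB_2$ and $M\in\cD$.
The half-braiding $\Phi(Z)\otimes M\to M\otimes\Phi(Z)$ maps $N\otimes M$ onto $M\otimes N$ for every subobject $N\subset\Phi(Z)$.
For $M=F_v(Y)$, this holds because it is inverse to the half-braiding of $M$, and it then follows for subquotients.
So it descends to isomorphisms $s_{U,M}:U\otimes M\to M\otimes U$ for all $U\in\cD_2$, which are natural and multiplicative in $M$.
For $M=F_v(Y)$, the isomorphism $s_{U,M}$ is the inverse of the half-braiding of $M$.
It is therefore independent of the presentation of $U$ as a subquotient, and natural and multiplicative in $U$.
By naturality in $M$, the same is true for every $M\in\cD$.
Thus $U\mapsto(U,s_{U,-})$ is a lift of $\cE$ to $\cZ(\cD)$ that centralizes $\cC$, and $F_v$ is parabolic.

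Finally, suppose that $F_v(Y)$ is simple, so that $\bar W$ is simple.
Put $a:=v(Y)$ and $b:=v(Y^*)$.
By \eqref{eq:lattices}, $W=z^aV+\fm W$, so $z^bW\subset z^{a+b}V+\fm V$.
Since $z^bW\not\subset\fm V$, we get $a+b\le0$, so $Y$ is pure.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Borel}}\label{sec:main}
We first show that parabolic functors can be composed.

\begin{lem}\label{lem:compose}
Let $F:\cC\to\cD$ be parabolic, with $\cE\subset\cD$ generated by the simple objects, and let $F':\cE^\rev\to\cD'$ be parabolic.
Then $\cC$ has a parabolic functor $F''$ such that $\ell(F''(Y))=\sum_S\ell(F'(S))$ for all $Y$, where $S$ runs over the composition factors of $F(Y)$ with multiplicity.
\end{lem}

\begin{proof}
Extension of scalars between algebraically closed fields preserves tensor categories, simple objects and central structures.
So we may assume that $\cD$ and $\cD'$ have the same ground field.
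The canonical algebra of $\cE^\rev$ is commutative for the reverse braiding too, that is, in $\cE\boxtimes\cE^\rev$.
Let $A$ be its image under the braided functor $\cE\boxtimes\cE^\rev\to\cZ(\cD\boxtimes\cD')$, and let $\cA$ be the monoidal category of $A$-modules in $\Ind(\cD\boxtimes\cD')$.
Define exact monoidal functors to $\cA$ by
\[
G(M):=(M\boxtimes\one)\otimes A\quad(M\in\cD),\qquad J(M'):=(\one\boxtimes M')\otimes A\quad(M'\in\cD').
\]

By \eqref{eq:BB}, $J$ identifies $\Ind\cD'$ with the category of modules that lie in $\Ind(\cE\boxtimes\cD')$, which is closed under subquotients in $\cA$.
Moreover, $G(S)\cong J(F'(S))$ for $S\in\cE$.
All simple objects of $\cD$ lie in $\cE$.
So the generators $G(M)\otimes J(M')$ of $\cA$ have finite length, and their composition factors lie in $J(\cD')$ and are rigid.
By Lemma \ref{lem:duals}(iii), the objects of finite length in $\cA$ form a tensor category.

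Put $F'':=G\circ F$, with target the tensor subcategory $\cD''$ generated by its image.
The formula for lengths is clear.
Let $\cE'\subset\cD'$ be generated by the simple objects.
Inside $\cZ(\cD\boxtimes\cD')$, both $\cC$ and $\cE'$ centralize $A$, and they centralize each other.
So they give mutually centralizing families of central objects of $\cA$.
The simple objects of $\cD''$ lie in $J(\cE')$, and thus $F''$ is parabolic.
\end{proof}

Now let $\cC$ be finitely generated of moderate growth, with a self-dual generator $X_0$.
The identity functor is parabolic, if we lift $\cE$ using the reverse braiding.
For any parabolic $F:\cC\to\cD$, Lemma \ref{lem:count} applied to $\Ind\cD$ gives
\[
\ell(F(Y)^{\otimes n})\le3\gd(Y\otimes Y^*)^{2n}.
\]
Hence $\cD$ has moderate growth, and we may choose $F$ with $\ell(F(X_0))$ maximal.
We will show that $\cE$ is toral.

The composition factors $S_1,\dots,S_m$ of $F(X_0)$ generate $\cE$, and their set is closed under duality.
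Let $v$ be a valuation on $\cE$, or equivalently on $\cE^\rev$.
Apply Proposition \ref{prop:parabolic} to $\cE^\rev$, and then Lemma \ref{lem:compose}.
By maximality, every $F_v(S_i)$ is simple.
Hence \emph{every $S_i$ is pure for every valuation}.

Let $\lambda_i$ be the real function $v\mapsto v(S_i)$ on the set of all valuations.
The group $\Lambda$ generated by the $\lambda_i$ is finitely generated and torsion free, so it is a lattice.
Assign to a monomial $\bigotimes_iS_i^{\otimes n_i}$ the weight $\sum_in_i\lambda_i$.
Let $\cE_\lambda$ consist of the subquotients of direct sums of monomials of weight $\lambda$.
A nonzero $Y\in\cE_\lambda$ has $v(Y)\le\lambda(v)$ and, by purity, $v(Y^*)\le-\lambda(v)$.
Since $v(Y)+v(Y^*)\ge0$, we get $v(Y)=\lambda(v)$ for all $v$.
So different $\cE_\lambda$ have no simple object in common, and $\cE=\bigoplus_{\lambda\in\Lambda}\cE_\lambda$ is a faithful grading.

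It remains to prove that $\cE_0$ is finite.
By Gordan's lemma, the monoid of monomials of weight $0$ is finitely generated.
Let $Y_0$ be the direct sum of $\one$ and a finite set of generators, and let $X:=\one\oplus S_1\oplus\dots\oplus S_m$.
The component of $X^{\otimes p}$ in $\cE_0$ is then $\preceq Y_0^{\otimes p}$.
Suppose that $Y_0^{\otimes p+1}\not\preceq Y_0^{\otimes p}$ for all $p$.
Then $Y_0^{\otimes n}\preceq X^{\otimes p}$ forces $p\ge n$, so Lemma \ref{lem:val} gives a valuation with $v(Y_0)\ge1$.
This is impossible, as $Y_0\in\cE_0$.
Therefore $Y_0^{\otimes p+1}\preceq Y_0^{\otimes p}$ for some $p$, and every object of $\cE_0$ is $\preceq Y_0^{\otimes p}$.
So $\cE_0$ is the category of comodules over the finite dimensional coefficient coalgebra of this object.
\qed

\subsection{Proof of Corollary \ref{cor:embed}}
By rigidity, it suffices to show that $K\otimes\Hom_\cC(\one,Y)\to\Hom_{\cZ(\cD)}(\one,F(Y))$ is bijective.
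It is injective because $F$ is exact.
For $Z\in\cC$, let $\varphi_Z:Y\to Y\otimes Z\otimes Z^*$ correspond to the endomorphism $c_{Z,Y}c_{Y,Z}-1$ of $Y\otimes Z$.
The intersection $Y'$ of the kernels of all $\varphi_Z$ is a finite intersection, and it is transparent, hence a multiple of $\one$.
A morphism $f:\one\to F(Y)$ in $\cZ(\cD)$ is killed by every $F(\varphi_Z)$, by naturality of the double braiding.
So $f$ factors through $F(Y')$, and comes from $K\otimes\Hom_\cC(\one,Y')$.
\qed

\section{Remarks}

\subsection{The hypotheses}\label{sec:hyp}
If $F$ is a Borel functor, then $\ell(X^{\otimes n})\le d(F(X))^n$ for the dimension function $d$ of Lemma \ref{lem:dim} below.
So among finitely generated braided tensor categories, the existence of a Borel functor is equivalent to moderate growth.

Without a braiding, Theorem \ref{thm:growth}(ii) is false.
The category of vector spaces graded by a nonabelian free group has moderate growth, but tensor powers of a generator have exponentially many distinct composition factors.

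\subsection{The finite part}\label{sec:finite}
For a finite braided tensor category, the identity is a Borel functor.
In particular, every braided fusion category occurs as $\cE_0$.
Nor can one expect the simple objects of $\cD$ to be invertible, as they are in the Lie--Kolchin theorem.
That would make all growth dimensions integers, which already fails for the Fibonacci category.

\subsection{Two questions}
The field $K$ arises from residue fields of valuations, and we have made no attempt to specialize it.

\begin{question}
Can one always take $K=\Bbbk$ in Theorem \ref{thm:Borel}?
\end{question}

We used exponential bounds for all objects, whereas the rigidity theorem of \cite{EP} needs only one inequality.
For symmetric tensor categories the two conditions agree, as explained in \cite[\S1]{EP}.
Our methods do not settle the braided case.

\begin{question}
Let $X$ be an object of a braided tensor category with $\dim\End(X^{\otimes n})<n!$ for some $n$. Is $\gd(X)$ finite?
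\end{question}

\section{Polynomial growth in braided tensor categories}\label{sec:growth}

We prove Theorem \ref{thm:growth}, first for toral categories and then in general by means of a Borel functor.

\subsection{Toral categories}
Let $\cE=\bigoplus_\lambda\cE_\lambda$ be toral, and put $\Delta:=\FPdim(\cE_0)$.

\begin{lem}\label{lem:dim}
The formula $d(Y):=\FPdim(Y\otimes Y^*)^{1/2}$, for homogeneous $Y$, extends to a homomorphism from the Grothendieck ring of $\cE$ to $\bbR$.
Its values are algebraic integers, and $d(Y^*)=d(Y)\ge\ell(Y)$ for all $Y$.
Each $\cE_\lambda$ has a projective generator $P_\lambda$ with $d(P_\lambda)\le\Delta$.
\end{lem}

\begin{proof}
The Grothendieck ring is commutative, and $\FPdim$ is invariant under duality.
So for $Y,Z\in\cE_\lambda$,
\[
\FPdim(Y\otimes Z^*)^2=\FPdim(Y\otimes Z^*)\FPdim(Z\otimes Y^*)=d(Y)^2d(Z)^2.
\]
Fixing $Z\neq0$, we see that $d$ is additive on $\cE_\lambda$.
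It is clearly multiplicative and invariant under duality, and it is at least $1$ on nonzero objects.
Frobenius--Perron dimensions are algebraic integers, hence so are the values of $d$.

Let $P(T)$ denote the projective cover of a simple $T\in\cE_0$, and let $0\neq Y\in\cE_\lambda$.
The objects $Y\otimes P(T)$ are projective, and
\[
Y\otimes P(T)\cong\bigoplus_{S\in\Irr\cE_\lambda}P(S)^{\oplus[Y^*\otimes S:T]}.
\]
Apply $d$, multiply by $d(T)$, sum over $T$ and cancel $d(Y)$.
This gives $\Delta=\sum_Sd(S)d(P(S))$, so we may take $P_\lambda:=\bigoplus_SP(S)$.
\end{proof}

\begin{lem}\label{lem:finite}
In a finite braided tensor category, $\ell(\Sym^nS)$ is polynomially bounded for every object $S$.
\end{lem}

\begin{proof}
Let $A:=\bigoplus_n\Sym^nS$, a commutative algebra, and let $\Phi$ be the free module functor.
For a projective generator $P$, consider the ordinary graded algebra
\[
B:=\End_A(\Phi(P))=\bigoplus_n\Hom(P,P\otimes\Sym^nS).
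\]
We have $\dim B_n\ge\ell(\Sym^nS)$.
Since $P$ is projective and $P\otimes S$ is a summand of a multiple of $P$, we have $B_n=B_1B_{n-1}$ for $n\ge1$.
So $B$ is finitely generated.

We show that $B$ satisfies a polynomial identity, by a count in the style of \cite{Reg}.
Put $W:=P\otimes P^*$, with iterated multiplication $\mu:W^{\otimes n}\to W$.
Then $B=\Hom_A(A,\Phi(W))$, and $b_1\cdots b_n=\Phi(\mu)(b_1\otimes\dots\otimes b_n)$.
As $\Phi$ is central, $\Phi(\beta_w)$ permutes the factors of $b_1\otimes\dots\otimes b_n$ according to $w$.
The dimension of $\Hom(W^{\otimes n},W)$ grows at most exponentially, so the $n!$ morphisms $\mu\beta_w$ are linearly dependent for large $n$.
A dependence is a multilinear identity for $B$.
Finally, a finitely generated algebra with a polynomial identity has polynomial growth, by a theorem of Berele \cite{Ber}.
\end{proof}

\begin{prop}\label{prop:toral}
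For homogeneous $S\in\cE$, the number $d(\Sym^nS)$ is polynomially bounded.
\end{prop}

\begin{proof}
If $S\in\cE_0$, this is Lemma \ref{lem:finite}.
Otherwise, by passing to a subcategory, we may assume that $\Lambda=\bbZ$ and $S\in\cE_1$.
We may also assume that $\Sym^nS\ne0$ for all $n$.
We claim that there is then $S'\in\cE_{-1}$ with $\Sym^nS'\ne0$ for all $n$.

Let $\fp$ be an ideal of $\bigoplus_n\Sym^nS$ which is maximal among those containing no $\Sym^nS$.
It is prime.
Let $\Phi$ be the functor from $\cE$ to its residue category (\S\ref{sec:residue}).
There is a nonzero, hence epic, morphism $\Phi(S)\to\one$.
Since $\gd\le d$, Lemma \ref{lem:count} gives
\[
\dim\Hom(\Phi(P_\nu),\Phi(P_\mu))\le3\Delta^4\qquad\text{for all }\mu,\nu\in\bbZ.
\]

Consider a strict chain $0=N_0\subset\dots\subset N_r\subset\Phi(P_\mu)$.
For each $i$, there is a homogeneous $Y_i$ and a morphism $\Phi(Y_i)\to N_i$ that does not land in $N_{i-1}$.
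Composing with the epimorphisms $\Phi(Y_i\otimes S^{\otimes n})\to\Phi(Y_i)$, we may assume that all $Y_i$ have the same degree $\nu$.
We may then assume that $Y_i=P_\nu$.
So the spaces $\Hom(\Phi(P_\nu),N_i)$ increase strictly, and $r\le3\Delta^4$.
Thus, for every projective $P\in\cE$, the object $\Phi(P)$ is a direct sum of indecomposables of length at most $b:=\lfloor3\Delta^4\rfloor$.

By the Harada--Sai lemma \cite{HS}, a composite of $2^b-1$ non-isomorphisms between indecomposables of length at most $b$ is zero.
But all composites in the chain of epimorphisms
\[
\cdots\to\Phi(P_0\otimes S^{\otimes2})\to\Phi(P_0\otimes S)\to\Phi(P_0)
\]
are nonzero.
So some component of one of these morphisms is an isomorphism.
Its inverse gives a nonzero morphism $\Phi(P_0\otimes S^{\otimes n})\to\Phi(P_0\otimes S^{\otimes n+1})$ for some $n$.
By duality, we get an epimorphism $e:\Phi(S')\to\one$ with $S'\in\cE_{-1}$.
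Every $e^{\otimes n}$ is epic, and is invariant under braids by naturality of the half-braiding.
Hence $\Sym^nS'\ne0$ for all $n$, proving the claim.

Let $U$ be the image of $S\boxtimes S'$ under the braided functor $\cE\boxtimes\cE^\rev\to\cZ(\cE)$.
Then $\Sym^nU$ surjects onto $\Sym^nS\otimes\Sym^nS'$, so $d(\Sym^nS)\le d(\Sym^nU)$.
The underlying object of $U$ lies in $\cE_0$.
We may therefore compute $\Sym^nU$ in $\cZ(\cE_0)$, which is a finite braided tensor category \cite[\S7.13]{EGNO}.
Now apply Lemma \ref{lem:finite}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}
We may assume that $\cC$ is finitely generated.
Let $F:\cC\to\cD$ be a Borel functor.
The categories $\cD$ and $\cE$ have the same Grothendieck ring, so $d(X):=d(F(X))$ is defined.
It is additive and multiplicative, and $d(X)\ge\ell(X)$.

We first show that $d(\Sym^nX)$ is polynomially bounded, which gives (iii).
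Choose a composition series $0=X_0\subset\dots\subset X_r=F(X)$, with layers $S_a\in\cE$.
Since $S_a$ centralizes $F(X)$, the half-braiding $F(X)\otimes S_a\to S_a\otimes F(X)$ maps $X_b\otimes S_a$ onto $S_a\otimes X_b$.
Therefore the braiding $c$ of $F(X)\otimes F(X)$ satisfies
\[
c(X_b\otimes X_a)\subset X_a\otimes X_b+X_{a-1}\otimes F(X),
\]
and it induces the inverse of the braiding of $\cE$ as a map $S_b\otimes S_a\to S_a\otimes S_b$.

Filter $F(X)^{\otimes n}$ by sums of the subobjects $X_{b_1}\otimes\dots\otimes X_{b_n}$, ordered lexicographically, and give $F(\Sym^nX)$ the quotient filtration.
If $b_i>b_{i+1}$, the $i$-th elementary braid carries this subobject into earlier terms, so the corresponding layer of $F(\Sym^nX)$ is zero.
If $b_i=b_{i+1}$, that braid induces the inverse braiding on the $i$-th and $(i+1)$-st factors of $S_{b_1}\otimes\dots\otimes S_{b_n}$.
So the remaining layers are quotients of the objects $\Sym^{n_1}S_1\otimes\dots\otimes\Sym^{n_r}S_r$, and
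\[
d(\Sym^nX)\le\sum_{n_1+\dots+n_r=n}\ \prod_{a=1}^rd(\Sym^{n_a}S_a).
\]
This is polynomially bounded by Proposition \ref{prop:toral}.

Next, choose a Borel functor $F'$ for $\cC^\rev$, with dimension function $d'$.
After extending scalars to a common field, $F\boxtimes F'$ is a Borel functor for $\cC\boxtimes\cC^\rev$, and the dimension of $Y\boxtimes Y'$ is $d(Y)d'(Y')$.
As $L$ is commutative, $I_{X^{\otimes n}}=(I_X)^n$ is a quotient of $\Sym^n(X^*\boxtimes X)$.
By \eqref{eq:I}, it contains $\bigoplus_SS^*\boxtimes S$, where $S$ runs over the isomorphism classes of composition factors of $X^{\otimes n}$.
The bound just proved, applied to $\cC\boxtimes\cC^\rev$, gives a polynomial $p$ with
\begin{equation}\label{eq:poly}
\sum_Sd(S)d'(S)\le p(n).
\end{equation}
In particular, $d(S)\le p(n)$ for each such $S$, so
\[
d(X)^n/p(n)\le\ell(X^{\otimes n})\le d(X)^n.
\]
Thus $\gd(X)=d(X)$ for every $X\in\cC$, and likewise $\gd(X)=d'(X)$.
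Now (i) follows from Lemma \ref{lem:dim}, and \eqref{eq:poly} is (ii).
\qed

{\footnotesize
\begin{thebibliography}{DMNO13}

\bibitem[Ber82]{Ber} A.~Berele, \emph{Homogeneous polynomial identities}, Israel J. Math. \textbf{42} (1982), 258--272.

\bibitem[Ber90]{Brk} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.

\bibitem[BKS19]{BKS} P.~Balmer, H.~Krause and G.~Stevenson, \emph{Tensor-triangular fields: ruminations}, Selecta Math. \textbf{25} (2019).

\bibitem[BN11]{BN} A.~Brugui\`eres and S.~Natale, \emph{Exact sequences of tensor categories}, Int. Math. Res. Not. (2011), 5644--5705.

\bibitem[CEO23]{CEO1} K.~Coulembier, P.~Etingof and V.~Ostrik, \emph{On Frobenius exact symmetric tensor categories}, Ann. of Math. \textbf{197} (2023), 1235--1279.

\bibitem[CEO24]{CEO2} K.~Coulembier, P.~Etingof and V.~Ostrik, \emph{Incompressible tensor categories}, Adv. Math. \textbf{457} (2024), arXiv:2306.09745.

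\bibitem[CF26]{CF} K.~Coulembier and J.~Flake, \emph{The Benson--Etingof--Ostrik conjecture for finite tensor categories}, arXiv:2610.04096.

\bibitem[CLR23]{CLR} T.~Creutzig, S.~Lentner and M.~Rupert, \emph{An algebraic theory for logarithmic Kazhdan--Lusztig correspondences}, arXiv:2306.11492.

\bibitem[Del02]{Del} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. \textbf{2} (2002), 227--248.

\bibitem[DMNO13]{DMNO} A.~Davydov, M.~M\"uger, D.~Nikshych and V.~Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677} (2013), 135--177.

\bibitem[EG08]{EG} P.~Etingof and S.~Gelaki, \emph{Quasisymmetric and unipotent tensor categories}, Math. Res. Lett. \textbf{15} (2008), 857--866.

\bibitem[EGNO15]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. 205, AMS, 2015.

\bibitem[EK21]{EK} P.~Etingof and A.~S.~Kannan, \emph{Lectures on symmetric tensor categories}, arXiv:2103.04878.

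\bibitem[EP24]{EP} P.~Etingof and D.~Penneys, \emph{Rigidity of non-negligible objects of moderate growth in braided categories}, arXiv:2412.17681.

\bibitem[Gan16]{Gan} I.~Ganev, \emph{The wonderful compactification for quantum groups}, arXiv:1609.04532.

\bibitem[HS70]{HS} M.~Harada and Y.~Sai, \emph{On categories of indecomposable modules I}, Osaka J. Math. \textbf{7} (1970), 323--344.

\bibitem[KW93]{KW} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. \textbf{16}, Part 2 (1993), 111--136.

\bibitem[McR26]{McR} R.~McRae, \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.

\bibitem[Ope26]{OAI} OpenAI, \emph{Fiber functors for finite symmetric tensor categories in positive characteristic}, preprint (2026), github.com/openai/math.

\bibitem[Reg72]{Reg} A.~Regev, \emph{Existence of identities in $A\otimes B$}, Israel J. Math. \textbf{11} (1972), 131--152.

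\bibitem[Sch01]{Sch} P.~Schauenburg, \emph{The monoidal center construction and bimodules}, J. Pure Appl. Algebra \textbf{158} (2001), 325--346.

\bibitem[SY26]{SY} K.~Shimizu and H.~Yadav, \emph{Ribbon categories from ind-exact algebras: simple current case}, arXiv:2603.28215.

\bibitem[Vin95]{Vin} E.~B.~Vinberg, \emph{The asymptotic semigroup of a semisimple Lie group}, in: Semigroups in algebra, geometry and analysis, de Gruyter, 1995, 293--310.

\end{thebibliography}
}

\end{document}
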